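\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{application}[theorem]{Application}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\En}{\mathcal E}
\newcommand{\bK}{\overline K}
\newcommand{\df}{\mathfrak d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{THE FIRST CORRECTION TO ONSAGER'S THEORY\\ OF HARD RODS AT ALL CONCENTRATIONS}
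\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{hard rods, Onsager theory, virial coefficients, Penrose trees}

\begin{abstract}
We determine the leading correction to Onsager's theory for hard spherocylinders with continuous positions and orientations in three dimensions. If $\eps$ is the ratio of diameter to length, the rescaled infinite-volume pressure differs from Onsager's by a multiple of $\eps\log(1/\eps)$, up to a remainder $O(\eps)$. The coefficient is an explicit integral over coplanar triples of orientations. The formula holds at every concentration, including the nematic regime, where the Mayer series diverges. It also holds across the isotropic--nematic transition, which it locates within a window of relative width $O(\eps)$. Our proofs rely on the vertex sum of Fern\'andez and Nguyen, which retains the repulsion between siblings in a Penrose tree. For thin rods this repulsion accounts for the whole logarithmic term. The same observation shows that no virial coefficient beyond the third contributes at this order.
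\end{abstract}
\maketitle

\section{Introduction}

The \emph{second virial approximation} describes a gas through its ideal entropy and the mean volume excluded by a pair of particles. In 1949 Onsager \cite{Ons} applied it to hard rods and found that repulsion alone can drive a transition from an isotropic fluid to an aligned, or \emph{nematic}, one. He justified the truncation by estimating the first neglected term. For rods whose diameter is $\eps$ times their length, he found the ratio of virial coefficients $B_3/B_2^2$ to be of order $\eps\log(1/\eps)$. The neglected coefficients were later examined by Straley \cite{Str} and Frenkel \cite{Fre}; see also the review \cite{VL}.

Onsager's estimate concerns one coefficient of a low-density series, while his theory is used at concentrations of order one. This leaves a basic question. Is $\eps\log(1/\eps)$ the true size of the error of the theory, in the nematic regime and at the transition as well as in the dilute gas? If so, what is its coefficient?

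The rigorous literature known to us does not reach this order. Jansen, Kuna and Tsagkarogiannis \cite{JKT} proved convergence of the density functional of rods at low density. Palffy-Muhoray, Virga and Zheng \cite{PVZ} argued for Onsager's functional by combining Penrose's tree identity with a mean-field approximation. Functionals of the same type have been derived for mean-field potentials \cite{BG}, and nematic order has been proved for particles with finitely many orientations \cite{DG,DGJ,He}. Recently Kwan and Pham \cite{KP} and Jenssen, Perkins, Potukuchi and Simkin \cite{JPPS} obtained variational formulas for discrete hard-core models in the analogous regime. These formulas give the leading exponential order. Our subject is the next term, and we claim no novelty for the leading one.

Two obstacles stand in the way.
\begin{itemize}
\item[(O1)] The Mayer series is not available. In the units used below its radius of convergence is at most $2/\pi$, while the transition is found numerically at a fugacity near $3000$.
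\item[(O2)] Nematic states can be rotated at no cost. Their long-wavelength fluctuations are expected to contribute to the pressure at order $\eps$, only a logarithm below the term we seek. Cutting space into boxes of fixed size produces much larger errors.
\end{itemize}

We deal with (O1) through an idea of Fern\'andez and Nguyen \cite{FN}, who extended to soft repulsions the approach of \cite{FP}. In Penrose's tree expansion \cite{Pen} they keep the Boltzmann factors between \emph{siblings} and discard the other non-tree factors. One generation of the tree is then described by a \emph{vertex sum} $\Psi$, which they iterate to dominate the Mayer series. Two features make this object the right one for rods. First, sibling edges are the only non-tree edges that close triangles, and triangles are the only cycles that produce a logarithm. Second, a single generation is an entire function. We therefore use $\Psi$ only once, at a negative and random argument, and leave all later generations inside the Gibbs measure. This is a form of the Kirkwood--Salzburg equation \cite{Rue}. It gives insertion probabilities to precision $O(\eps)$ at every fugacity.

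We deal with (O2) by a renormalization step. The rods are made thicker and slightly longer, passing through soft repulsions, and space is then contracted to restore their length. The contraction reduces the error per unit volume by a fixed factor. Hence the fluctuations never have to be computed, and their contributions add up to a convergent series.

The outcome is Theorem \ref{th:main}, which answers the question above. We apply it to the isotropic regime, the nematic regime and the location of the transition. Theorem \ref{th:virial} gives the corresponding statement for the virial coefficients.

\section{Assumptions and definitions}

Let $\Sp$ be the set of unoriented directions in $\mathbb R^3$, represented by unit vectors $\pm\omega$, with the uniform probability $d\omega$. Let $\Lambda$ be a cubic torus of side at least $10$, and put $X=\Lambda\times\Sp$ with measure $dx=dr\,d\omega$. A \emph{rod} $x=(r,\omega)$ of length $\ell$ has as its axis the segment of length $\ell$ with centre $r$ and direction $\omega$. We set $h_{\ell,d}(x,x')=1$ if the two axes are at distance less than $d$, and $h_{\ell,d}(x,x')=0$ otherwise.

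For a symmetric function $H:X^2\to[0,1]$ and a bounded fugacity $\lambda\ge0$, the partition function is
\begin{equation}\label{eq:Xi}
\Xi_\Lambda(H,\lambda)=\sum_{n\ge0}\frac1{n!}\int_{X^n}\prod_i\lambda(x_i)\prod_{i<j}\bigl[1-H(x_i,x_j)\bigr]\,dx_1\cdots dx_n .
\end{equation}
We write $\E$ for the associated Gibbs expectation. The \emph{rescaled pressure} of hard rods of length $1$ and diameter $\eps$ is
\begin{equation}
p_\eps(z)=\lim_{|\Lambda|\to\infty}\frac{\eps}{|\Lambda|}\log\Xi_\Lambda(h_{1,\eps},z/\eps).
\end{equation}
The interaction is repulsive and of finite range, so the limit exists and agrees with the one for free boundary conditions \cite{Rue}. It is convex in $\log z$. Both $p_\eps$ and its one-sided derivatives in $\log z$ lie in $[0,z]$.

Let $k$ be the operator on $L^2(\Sp)$ with kernel $k(\omega,\omega')=2|\omega\times\omega'|$. \emph{Onsager's functional} and \emph{Onsager's pressure} are
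\begin{equation}
\varphi_z(\sigma)=\int\sigma\Bigl(1-\log\frac\sigma z\Bigr)d\omega-\frac12\ip{\sigma}{k\sigma},
\qquad P(z)=\sup_{\sigma\ge0}\varphi_z(\sigma).
\end{equation}
We denote by $\M_z$ the set of maximizers, and put $\rho(\sigma)=\int\sigma\,d\omega$. By Lemma \ref{lem:loj} below, $\M_z$ is a non-empty compact set of continuous functions.

For $e\in\Sp$ let $\mu_e$ be the uniform probability on the circle of directions orthogonal to $e$. The \emph{coplanar integral} of a continuous function $\sigma$ is
\begin{equation}\label{eq:a}
a(\sigma)=\frac{2\pi}3\int_\Sp de\int|\omega_1\times\omega_2|\,|\omega_2\times\omega_3|\,|\omega_3\times\omega_1|\prod_{i=1}^3\sigma(\omega_i)\,\mu_e(d\omega_i).
\end{equation}
If $\sigma$ is a constant $\rho$, then $a(\sigma)=\rho^3/2$. Indeed, three random lines in a plane make angles $\alpha_i$ that are uniform on the simplex $\sum\alpha_i=\pi$, and $\prod\sin\alpha_i=\frac14\sum\sin2\alpha_i$ has mean $3/(4\pi)$.

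Throughout the paper
\[
\delta=\delta(\eps)=\eps\log(1/\eps).
\]
The constants $c,C>0$, and those implicit in $O(\cdot)$, never depend on $\eps$, on $\Lambda$ or on points of $X$.

\section{Results on the pressure}

\subsection{General result}

\begin{theorem}\label{th:main}
Let $z>0$ and $\nu_0\ge0$, and define
\begin{equation}
\Gamma_z(\nu)=\max_{\sigma\in\M_z}\bigl[\nu\rho(\sigma)-a(\sigma)\bigr].
\end{equation}
There is $C=C(z,\nu_0)$ such that, for $0<\eps\le1/2$ and $|\nu|\le\nu_0$,
\begin{equation}\label{eq:main}
\bigl|\,p_\eps(ze^{\nu\delta})-P(z)-\delta\,\Gamma_z(\nu)\bigr|\le C\eps .
\end{equation}
In particular, for every $z>0$,
\begin{equation}\label{eq:main0}
p_\eps(z)=P(z)-\eps\log(1/\eps)\,\min_{\sigma\in\M_z}a(\sigma)+O(\eps).
\end{equation}
\end{theorem}

\begin{remark}
No uniqueness or non-degeneracy of the maximizers is assumed. The parameter $\nu$ resolves the range of fugacities in which the correction decides between competing maximizers. A remainder smaller than $O(\eps)$ should not be expected, since the rounded edges of the excluded region already change $B_2$ by a relative amount of order $\eps$.
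\end{remark}

\subsection{Applications}

We need some facts about the limiting variational problem. They are essentially known (compare \cite{KR,Vol,CP}), and we include a proof in Section \ref{ss:onsager}. Let $\rho_0(z)$ be the solution of $\rho_0e^{\pi\rho_0/2}=z$.

\begin{proposition}\label{prop:phase}
There is $z_c\in(0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] For $z<z_c$ the only maximizer is the constant $\rho_0(z)$. For $z>z_c$ no maximizer is constant.
\item[(ii)] $\M_{z_c}$ consists of the constant $\rho_I=\rho_0(z_c)$ and a non-empty compact set $\M'$ of non-constant functions, all with $\rho(\sigma)>\rho_I$.
\end{itemize}
\end{proposition}

\begin{application}[{\bf The isotropic regime}]
For every $z<z_c$, with $\rho_0=\rho_0(z)$,
\[
p_\eps(z)=\rho_0+\frac\pi4\rho_0^2-\frac12\rho_0^3\,\eps\log(1/\eps)+O(\eps).
\]
This is what the first three virial coefficients predict. It holds up to the transition, which lies numerically at $\pi\rho_I/4\approx3.29$ \cite{VL}.
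\end{application}

\begin{application}[{\bf The nematic regime}]
Maximizers are strictly positive, so the coefficient in \eqref{eq:main0} never vanishes. Thus, also for $z>z_c$, Onsager's theory overestimates the pressure of thin rods at given fugacity by an amount of exact order $\eps\log(1/\eps)$.
\end{application}

The last application is the displacement of the transition. Let
\begin{equation}
\nu_*=\min_{\sigma\in\M'}\frac{a(\sigma)-\rho_I^3/2}{\rho(\sigma)-\rho_I},
\end{equation}
and let $\rho_N>\rho_I$ be the density of a function attaining the minimum. Denote by $\varrho_\eps(z)$ the rescaled density of the gas, that is, either one-sided derivative of $p_\eps$ with respect to $\log z$.

\begin{corollary}\label{cor:shift}
There is $C$ such that, for $0<\eps\le1/2$ and $0<B\le\log(1/\eps)$,
\[
\varrho_\eps\bigl(z_ce^{\nu_*\delta-B\eps}\bigr)\le\rho_I+\frac CB,
\qquad
\varrho_\eps\bigl(z_ce^{\nu_*\delta+B\eps}\bigr)\ge\rho_N-\frac CB .
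\]
\end{corollary}

\begin{proof}
The function $\Gamma_{z_c}$ has slope $\rho_I$ to the left of $\nu_*$ and slope at least $\rho_N$ to the right. Apply \eqref{eq:main} at $\nu_*$ and at $\nu_*\pm B/\log(1/\eps)$, and compare the derivatives of the convex function $p_\eps$ with its chords.
\end{proof}

The density therefore rises from isotropic to nematic values at $z=z_c[1+\nu_*\eps\log(1/\eps)+O(\eps)]$. We do not address whether this rise is a true discontinuity at fixed $\eps$, nor the question of long-range order.

\section{Results on virial coefficients}

Let $B_n$ be the virial coefficients of the isotropic gas of rods of length $1$ and diameter $\eps$. Thus the unscaled pressure at density $\varrho$ is $\varrho+\sum_{n\ge2}B_n\varrho^n$, and $B_2=\pi\eps/4+O(\eps^2)$.

\begin{theorem}\label{th:virial}
There is $C$ such that, for all small $\eps$,
\[
\frac{B_3}{B_2^2}=\frac{16}{\pi^2}\,\eps\log(1/\eps)+O(\eps),
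\qquad
\frac{|B_n|}{B_2^{n-1}}\le C^n\eps\quad\text{for all }n\ge4 .
\]
\end{theorem}

The first formula makes Onsager's estimate precise. The second says that the logarithm is confined to the third coefficient.

\section{Preliminary bounds}

\subsection{Cycles of rods}

We compare two kinds of rods. Given $0<\eps\le1/4$ and $1\le\ell\le5/4$, put $\ell_0=1$, $\ell_1=\ell$ and
\begin{equation}\label{eq:K01}
K_0=\frac{h_{1,\eps}}{\eps},\qquad K_1=\frac{h_{\ell,\,2\eps/\ell^2}}{2\eps},\qquad \bK=K_0+K_1 .
\end{equation}
Kernels are identified with operators on $L^2(X)$, and $K^{(n)}$ is the kernel of the $n$-th power of $K$. The operator $k$ acts on the variable $\omega$. Functions on $\Sp$ are also regarded as functions on $X$. The average along a rod is
\[
(A_\ell f)(r,\omega)=\int_{-1/2}^{1/2}f(r+t\ell\omega,\omega)\,dt,\qquad A=A_1 .
\]
It acts on the Fourier transform in $r$ as multiplication by $\sinc(\ell\,\xi\cdot\omega/2)$, where $\sinc t=\sin t/t$. Finally, let
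\begin{equation}
q(\theta)=(1-\theta)^3+3\theta(1-\theta)^2\ell^{-2}+\bigl[3\theta^2(1-\theta)+\theta^3\bigr]\ell^{-3}.
\end{equation}
Its coefficients in the Bernstein basis are non-increasing, so $q$ decreases on $[0,1]$ from $1$ to $\ell^{-3}$.

\begin{lemma}\label{lem:cycles}
The following hold uniformly in $\ell$.
\begin{itemize}
\item[(i)] $\|K_i-A_{\ell_i}kA_{\ell_i}\|\le C\eps$ for $i=0,1$.
\item[(ii)] For all $x,x'\in X$,
\[
\bK(x,x')\le \frac C\eps,\quad \int\bK(x,y)\,dy\le C,\quad \bK^{(3)}(x,x)\le C\log\frac1\eps,\quad \bK^{(4)}(x,x')\le C .
\]
\item[(iii)] If $\sigma$ is Lipschitz on $\Sp$ and $K=(1-\theta)K_0+\theta K_1$, then
\[
|\Lambda|^{-1}\tr(\sigma K)^3=6\,q(\theta)\,a(\sigma)\log(1/\eps)+O(1).
\]
This holds for each coefficient of the polynomials in $\theta$, uniformly for $\sigma$ of bounded Lipschitz norm.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d_0=\eps$ and $d_1=2\eps/\ell^2$. For fixed orientations, the excluded set of relative positions is the $d_i$-neighbourhood of the parallelogram $\{t\omega+t'\omega':|t|,|t'|\le\ell_i/2\}$. It consists of a slab of thickness $2d_i$ over the parallelogram and a rim of volume $O(\eps^2)$. This gives the first two bounds in (ii). It also shows that the Fourier transform of $K_i$ in the relative position is
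\[
m_i(\xi;\omega,\omega')=m_i^0(\xi;\omega,\omega')\sinc(d_i\,\xi\cdot n)+O(\eps),
\]
where $n$ is the unit normal to the parallelogram and
\[
m_i^0=k(\omega,\omega')\sinc(\ell_i\xi\cdot\omega/2)\sinc(\ell_i\xi\cdot\omega'/2)
\]
is the symbol of $A_{\ell_i}kA_{\ell_i}$. We have $\int\sinc^2(\ell_i\xi\cdot\omega/2)\,d\omega\le\min(1,\pi/|\xi|)$ and $|1-\sinc t|\le|t|$. Hence, in the Hilbert--Schmidt norm on $L^2(\Sp)$,
\begin{equation}\label{eq:HS}
\|m_i^0(\xi)\|\le\frac C{1+|\xi|},\qquad\|m_i(\xi)-m_i^0(\xi)\|\le C\eps,\qquad\int\|m_i(\xi)\|^2d\xi\le\frac C\eps .
\end{equation}
The last bound is Plancherel's identity. The second bound proves (i).

Overlapping rods have centres less than $2$ apart, so cycles of length at most $4$ do not wind around the torus. Their weights can thus be computed in $\mathbb R^3$. There $\bK^{(n)}(x,x)$ does not depend on $x$, by Euclidean invariance, and it equals $(2\pi)^{-3}\int\tr(m_0+m_1)^n\,d\xi$. For $n=3,4$, the region $|\xi|>1/\eps$ contributes at most $C\eps^{n-2}/\eps\le C$ by \eqref{eq:HS}. In the remaining region the integrand is $O((1+|\xi|)^{-n})$. This proves (ii) on the diagonal. The Cauchy--Schwarz inequality extends the bound on $\bK^{(4)}$ to $x\ne x'$.

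For (iii) we evaluate $(2\pi)^{-3}\int\tr(\sigma m_i\sigma m_j\sigma m_l)\,d\xi$. By \eqref{eq:HS}, at a cost $O(1)$ we may restrict to $2\le|\xi|\le1/\eps$ and replace each $m$ by $m^0$. Let $e=\xi/|\xi|$. The variable $e\cdot\omega$ is uniform on $[-1,1]$, and $\int_{\mathbb R}\sinc(\ell_it)\sinc(\ell_jt)\,dt=\pi/\max(\ell_i,\ell_j)$. So for Lipschitz $f$,
\[
\int f(\omega)\sinc\frac{\ell_i\xi\cdot\omega}2\,\sinc\frac{\ell_j\xi\cdot\omega}2\,d\omega
=\frac{\pi}{|\xi|\max(\ell_i,\ell_j)}\int f\,d\mu_e+O\Bigl(\frac{\log|\xi|}{|\xi|^2}\Bigr).
\]
Apply this to each of the three orientations in the trace. The total error is $O(|\xi|^{-4}\log|\xi|)$, which is integrable. The main term integrates to
\[
\frac{6\,a(\sigma)\log(1/\eps)}{\max(\ell_i,\ell_j)\max(\ell_j,\ell_l)\max(\ell_l,\ell_i)}+O(1).
\]
Summing over $i,j,l$ with the weights $1-\theta$ and $\theta$ gives (iii).
\end{proof}

\subsection{Onsager's functional}\label{ss:onsager}

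We use {\L}ojasiewicz's inequality \cite{Loj}: if $f$ is real-analytic on an open subset of $\mathbb R^n$ and has a non-empty zero set, then on each compact subset $|f|\ge c\,\dist(\cdot,f^{-1}(0))^N$ for some $c,N>0$. The reduction to finite dimensions below follows the pattern of \cite{Sim}. Norms and distances on $\Sp$ are those of $L^2$ unless stated otherwise.

\begin{lemma}\label{lem:loj}
Let $z>0$.
\begin{itemize}
\item[(i)] $\M_z$ is not empty, and its elements satisfy $\sigma=ze^{-k\sigma}$. They are therefore uniformly Lipschitz and take values in $[ze^{-2z},z]$, and $\M_z$ is compact in $C(\Sp)$.
\item[(ii)] For each $Z>z$ there are $C$ and $N\ge2$ such that $\dist(\sigma,\M_z)^N\le C\,[P(z)-\varphi_z(\sigma)]$ whenever $0\le\sigma\le Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Replacing $\sigma$ by $\min(\sigma,z)$ increases $\varphi_z$, so it suffices to maximize over $0\le\sigma\le Z$. Let $\Pi$ project onto the spherical harmonics up to a degree so large that $\|(1-\Pi)k\|\le1/(2Z)$. Then $k'=k+2\Pi\ge-1/(2Z)$. For $g$ in the range of $\Pi$, the map
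\[
\sigma\mapsto\varphi_z(\sigma)-\|g-\Pi\sigma\|^2
\]
is therefore strongly concave on $\{0\le\sigma\le Z\}$. Its maximizer $\sigma_g$ is Lipschitz in $g$. Its maximum $\psi(g)$ is continuous and tends to $-\infty$ at infinity. So $\psi$ attains its supremum $P(z)$, and it does so exactly on $\Pi\M_z$, where $\sigma_g\in\M_z$. Maximizers of $\varphi_z$ are positive because the entropy has infinite slope at $0$, and the first variation gives (i).

For $g$ near $\Pi\M_z$, solve $\sigma=z\exp(2g-k'\sigma)$ in $C(\Sp)$ by the analytic implicit function theorem. The linearization $1+\sigma k'$ at $\sigma\in\M_z$ is a compact perturbation of the identity, and it is injective because $1/\sigma+k'>0$. The solution is smaller than $Z$ and is a critical point of the concave map above, so it equals $\sigma_g$. Hence $\psi$ is analytic near $\Pi\M_z$. By {\L}ojasiewicz's inequality and continuity, $P(z)-\psi(g)\ge c\,\dist(g,\Pi\M_z)^N$ on bounded sets. Now take $g=\Pi\sigma$. Strong concavity gives
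\[
P(z)-\varphi_z(\sigma)\ge P(z)-\psi(g)+c\|\sigma-\sigma_g\|^2,
\]
while $\dist(\sigma,\M_z)\le\|\sigma-\sigma_g\|+C\dist(g,\Pi\M_z)$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:phase}]
Let $\kappa_j$ be the eigenvalue of $k$ on the harmonics of even degree $j$. Direct integration gives $\kappa_0=\pi/2$ and $\kappa_2=-\pi/16$. The kernel $2-k$ is a series, with positive coefficients, in the positive semidefinite kernels $(\omega\cdot\omega')^{2n}$, $n\ge1$. Hence $\kappa_j<0$ for $j\ge2$. By Mercer's theorem $\sum(2j+1)\kappa_j=k(\omega,\omega)=0$, so $|\kappa_j|\le\pi/48$ for $j\ge4$.

The best constant function gives the value $P_0=\rho_0+\pi\rho_0^2/4$, and $dP_0/d\log z=\rho_0$. A maximizer $\sigma$ satisfies
\[
P_0\le P=\rho(\sigma)+\tfrac12\ip\sigma{k\sigma}\le\rho(\sigma)+\tfrac\pi4\rho(\sigma)^2,
\]
and the last inequality is strict unless $\sigma$ is constant. So $\rho(\sigma)\ge\rho_0$, strictly if $\sigma$ is not constant. As $\rho(\sigma)$ is a subgradient of $P$ in $\log z$, the difference $P-P_0$ is non-decreasing. It vanishes for $z<2/\pi$, where $\sigma\mapsto ze^{-k\sigma}$ is a contraction.

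When $\rho_0=16/\pi$, take $Y=\frac12[3(\omega\cdot e)^2-1]$. In the expansion of $\varphi_z(\rho_0(1+tY))-P_0$ the terms of order $t$ and $t^2$ vanish, and the cubic term is $\frac16\rho_0t^3\int Y^3$, with $\int Y^3=2/35$. So $P>P_0$ there. Thus $z_c=\max\{z:P=P_0\}$ is finite and $\rho_I<16/\pi$. Part (i) follows, since for $z<z_c$ the only subgradient of $P$ is $\rho_0$.

The operator $1+\rho_Ik$ is invertible. By the implicit function theorem, $\rho_0(z)$ is the only solution of $\sigma=ze^{-k\sigma}$ near $\rho_I$ for $z$ near $z_c$. Hence $\rho_I$ is isolated in $\M_{z_c}$, and a uniform limit of maximizers along a sequence $z\downarrow z_c$ is a non-constant element of $\M_{z_c}$. This proves (ii).
\end{proof}

\subsection{Profiles that vary in space}

Fix $z$ and write $P$, $\varphi$, $\M$ for $P(z)$, $\varphi_z$, $\M_z$. For $V:X\to(0,\infty)$ put
\[
V_r=V(r,\cdot),\qquad S(V)=\int_XV\Bigl(1-\log\frac Vz\Bigr),\qquad N_\lambda=(1-\lambda)AkA+\lambda A_\ell kA_\ell .
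\]
The next lemma says that nearly optimal profiles are locally close to a single maximizer. It is important that it covers negative $\lambda$.

\begin{lemma}\label{lem:stab}
Given $0<m<Z$, there are $\ell\in(1,5/4]$, $\gamma\in(0,1)$ and $c,C>0$ with the following property. For each $|\lambda|\le2$ and each measurable $V:X\to[m,Z]$ there is a number $\df\ge0$ such that
\begin{gather}
S(V)-\tfrac12\ip V{N_\lambda V}\le(P-c\,\df)|\Lambda|,\label{eq:stab}\\
\int_\Lambda\;\min_{\sigma\in\M}\int_{|r'-r|\le4}\|V_{r'}-\sigma\|\,dr'\,dr\le C\,\df^\gamma|\Lambda| .\label{eq:rigid}
\end{gather}
\end{lemma}

\begin{proof}
Consider the quadratic form
\[
\En(f)=\|f\|^2-\|Af\|^2=\frac12\int_X\iint_{[-1/2,1/2]^2}|f(r+t\omega,\omega)-f(r+t'\omega,\omega)|^2\,dt\,dt'\,dx .
\]
Its symbol $1-\sinc^2(\xi\cdot\omega/2)$ is comparable to $\min((\xi\cdot\omega)^2,1)$. The function $t(1-\log(t/z))+t^2/(2Z)$ is concave on $[0,Z]$, so Jensen's inequality along the rods gives
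\begin{equation}\label{eq:jensen}
S(V)\le S(AV)-\En(V)/(2Z).
\end{equation}

Put $\eta=\ell-1$, $\Delta=A_\ell-A$ and $\widetilde V=AV+\lambda\Delta V$. We have $|\Delta V|\le2\eta Z$, so $m/2\le\widetilde V\le2Z$ for small $\eta$. The symbol of $\Delta$ is $O(\eta\min((\xi\cdot\omega)^2,1))$. Therefore
\[
\|\Delta V\|^2\le C\eta^2\En(V),\qquad|\ip f{\Delta V}|\le C\eta\,\En(f)^{1/2}\En(V)^{1/2}.
\]
The integral formula for $\En$ gives $\En(\log(AV/z))\le m^{-2}\En(AV)\le m^{-2}\En(V)$. Taylor's formula then yields
\[
S(\widetilde V)\ge S(AV)-\lambda\ip{\log(AV/z)}{\Delta V}-C\|\Delta V\|^2\ge S(AV)-C\eta\,\En(V).
\]
Moreover $\ip V{N_\lambda V}=\ip{\widetilde V}{k\widetilde V}+(\lambda-\lambda^2)\ip{\Delta V}{k\Delta V}$. Together with \eqref{eq:jensen}, this shows that for small $\eta$
\[
S(V)-\tfrac12\ip V{N_\lambda V}\le\int_\Lambda\varphi(\widetilde V_r)\,dr-\frac{\En(V)}{4Z}.
\]
So \eqref{eq:stab} holds with
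\[
\df=\frac1{|\Lambda|}\Bigl(\En(V)+\int_\Lambda\bigl[P-\varphi(\widetilde V_r)\bigr]dr\Bigr).
\]

In proving \eqref{eq:rigid} we may assume $\df\le1$. Since $\|V-\widetilde V\|^2\le C\En(V)$, Lemma \ref{lem:loj}(ii) and H\"older's inequality give
\begin{equation}\label{eq:distM}
\int_\Lambda\dist(V_r,\M)\,dr\le C\df^{1/N}|\Lambda| .
\end{equation}
Different points are compared by velocity averaging \cite{GLPS}. For $0<b\le1$ the set $\{\omega:|\xi\cdot\omega|\le b\}$ has measure at most $b/|\xi|$. Splitting the $\omega$-integral accordingly, we obtain for the Fourier coefficients
\[
\|k\widehat V(\xi)\|^2\le\frac{Cb}{|\xi|}\|\widehat V(\xi)\|^2+\frac C{b^2}\int\min((\xi\cdot\omega)^2,1)\,|\widehat V(\xi,\omega)|^2d\omega\qquad(\xi\neq0).
\]
For $|v|\le4$, multiply by $|e^{i\xi\cdot v}-1|^2\le\min(4,8|\xi|)$, sum over $\xi$ and optimize in $b$. The result is
\begin{equation}\label{eq:velav}
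\int_\Lambda\|k(V_{r+v}-V_r)\|^2dr\le C\df^{1/3}|\Lambda| .
\end{equation}
By Lemma \ref{lem:loj}(i), $\|\sigma-\sigma'\|\le z\|k(\sigma-\sigma')\|$ for $\sigma,\sigma'\in\M$. So if $\sigma$ is a point of $\M$ nearest to $V_r$, then
\[
\|V_{r+v}-\sigma\|\le C\dist(V_r,\M)+C\dist(V_{r+v},\M)+z\|k(V_{r+v}-V_r)\| .
\]
Integrating and using \eqref{eq:distM} and \eqref{eq:velav} proves \eqref{eq:rigid} with $\gamma=\min(1/N,1/6)$.
\end{proof}

\section{Expression of the insertion probabilities}

\subsection{The vertex sum}

For an integrable function $\mu:X\to\mathbb C$ let
\begin{equation}
\Psi(\mu)=\sum_{n\ge0}\frac1{n!}\int_{X^n}\prod_i\mu(y_i)\prod_{i<j}\bigl[1-H(y_i,y_j)\bigr]\,dy_1\cdots dy_n .
\end{equation}
When $\mu$ contains a factor $H(x,\cdot)$, this is the vertex sum of \cite{FN} at $x$. The points $y_i$ are the children of $x$, and the last product is the repulsion between siblings.

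\begin{lemma}\label{lem:vertex}
Suppose $\int|\mu|\le C$. Put $\alpha=\int\mu$ and $\beta=\iint\mu(y)H(y,y')\mu(y')$. Let $\bar\beta$ be the latter integral with $|\mu|$ in place of $\mu$, and let
\[
\bar\gamma=\iiint|\mu(y)|H(y,y')|\mu(y')|H(y',y'')|\mu(y'')| .
\]
Then $\Psi(-\mu)=\exp(-\alpha-\beta/2)+O(\bar\beta^2+\bar\gamma)$.
\end{lemma}

\begin{proof}
Write $H_e$ for the factor attached to a pair $e=\{i,j\}$. Then
\[
0\le\prod_e(1-H_e)-1+\sum_eH_e\le\sum_{e\ne e'}H_eH_{e'} .
\]
Inserting $1-\sum_eH_e$ in the series gives $e^{-\alpha}(1-\beta/2)$. There are at most $n^4$ terms on the right. Each contributes at most $C^n\bar\beta^2/n!$ if $e$ and $e'$ are disjoint, and $C^n\bar\gamma/n!$ otherwise.
\end{proof}

\subsection{One generation in the Gibbs state}\label{ss:onegen}

In this subsection $\eps\le s\le2\eps$, and $K$ is a symmetric kernel with $0\le K\le\bK$ and $H=sK\le1$. We consider the gas \eqref{eq:Xi} with fugacity $\zeta/s$, where $\zeta:X\to[0,Z]$. Constants depend only on $Z$. For a configuration $\mathbf x$ define the random functions
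\begin{equation}\label{eq:fields}
\begin{aligned}
W(x)&=\prod_{y\in\mathbf x}[1-H(x,y)],&\qquad u&=\zeta W,\\
D(x,x')&=s\int K(x,y)u(y)K(y,x')\,dy,&\qquad T(x)&=\int K(x,x')u(x')D(x,x')\,dx',\\
U&=\exp(-Ku-T/2),&\qquad V&=\zeta U .
\end{aligned}
\end{equation}
Thus $\E W(x)$ is the probability of inserting a rod at $x$, and $\E u/s$ is the one-point density. The term $T$ comes from the repulsion between siblings. By Lemma \ref{lem:cycles}(ii),
\[
Ku\le C,\qquad T\le C\delta,\qquad D\le C\eps\bK^{(2)}\le C,\qquad\eps\bK^{(3)}\le C .
\]

\begin{proposition}\label{prop:onegen}
Let $1\le n\le3$, $x_1,\dots,x_n\in X$ and $\emptyset\ne I\subset\{1,\dots,n\}$. Put $\Theta=\prod_{i\in I}U(x_i)\prod_{i\notin I}W(x_i)$. Then
\begin{equation}\label{eq:first}
\E\prod_iW(x_i)=\E\,\Theta+O\Bigl(\eps+\eps\sum_{i<j}\bigl(\bK^{(2)}+\bK^{(3)}\bigr)(x_i,x_j)\Bigr).
\end{equation}
For $n=2$, with all kernels evaluated at $(x_1,x_2)$, we have more precisely
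\begin{equation}\label{eq:second}
\E\,W(x_1)W(x_2)=\E\,\Theta(1+D)+O\bigl(\eps+\eps\bK^{(3)}+(\eps\bK^{(2)})^2\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Write $H_i=H(x_i,\cdot)$, and let
\[
f=\prod_{i\notin I}(1-H_i),\qquad\chi=f\Bigl[1-\prod_{i\in I}(1-H_i)\Bigr].
\]
Then $\prod_iW(x_i)=\prod_{y\in\mathbf x}(f-\chi)(y)$. Expand this product according to the set of particles that receive the factor $-\chi$, and integrate over these particles first in \eqref{eq:Xi}. Each of them interacts with the remaining particles through a factor $W$. We obtain the exact identity
\begin{equation}\label{eq:KS}
\E\prod_iW(x_i)=\E\Bigl[\Psi(-\chi u/s)\prod_{i\notin I}W(x_i)\Bigr].
\end{equation}

We apply Lemma \ref{lem:vertex} with $\mu=\chi u/s$. We have $\chi=\sum_{i\in I}H_i-R$ with $0\le R\le\sum_{i<j}H_iH_j$, and $R=H_1H_2$ when $n=2$. Hence
\[
\alpha=\sum_{i\in I}Ku(x_i)-\frac1s\int Ru,\qquad0\le\frac1s\int Ru\le C\eps\sum_{i<j}\bK^{(2)}(x_i,x_j),
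\]
and $s^{-1}\int Ru=D(x_1,x_2)$ when $n=2$. In $\beta$, the terms $H_i(y)H_i(y')$ give $\sum_{i\in I}T(x_i)$. Every other term is bounded by a sum of products $H_i(y)H_j(y')$ with $i\ne j$. So
\[
\bar\beta=\beta=\sum_{i\in I}T(x_i)+O\Bigl(\eps\sum_{i<j}\bK^{(3)}(x_i,x_j)\Bigr).
\]
In $\bar\gamma$ we bound $\chi(y')$ by $1$, which gives $\bar\gamma\le C\eps\sum_{i,j}\bK^{(4)}(x_i,x_j)\le C\eps$. Since $\delta^2\le C\eps$, we conclude that
\[
\Psi(-\mu)=\exp\Bigl(\frac1s\int Ru\Bigr)\prod_{i\in I}U(x_i)+O\Bigl(\eps+\eps\sum_{i<j}\bK^{(3)}(x_i,x_j)\Bigr).
\]
Expanding the exponential to order zero or one gives \eqref{eq:first} or \eqref{eq:second}.
\end{proof}

For a symmetric kernel $N$ with $|N|\le C\bK$, define the \emph{triangle form}
\[
\T_N(f_1,f_2,f_3)=s\iiint f_1(x)N(x,x')f_2(x')K(x',y)f_3(y)K(y,x)\,dx\,dx'\,dy .
\]
By Lemma \ref{lem:cycles}(ii), each of the three marginals of the measure $s\bK(x,x')\bK(x',y)\bK(y,x)$ has density at most $C\delta$. We write $F\simeq G$ when $\E F=\E G+O(\eps|\Lambda|)$.

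\begin{corollary}\label{cor:int}
We have $\int u\simeq\int V$, and the following hold.
\begin{itemize}
\item[(i)] Suppose each $f_i$ is $u$, $V$ or a bounded deterministic function. Then replacing $u$ by $V$ in any argument of $\T_N(f_1,f_2,f_3)$ changes its expectation by $O(\eps|\Lambda|)$.
\item[(ii)] $\ip u{Nu}\simeq\ip V{Nu}+\T_N(V,V,V)\simeq\ip V{NV}+\T_N(V,V,V)$.
\item[(iii)] If $\zeta$ is a positive constant, then
\[
\int u+\tfrac12\ip u{Nu}\simeq\int V\Bigl(1-\log\frac V\zeta\Bigr)-\tfrac12\ip V{(2K-N)V}+\tfrac12\T_{N-K}(V,V,V).
\]
\end{itemize}
\end{corollary}

\begin{proof}
The first claim is \eqref{eq:first} with $n=1$. For (i) we integrate the error in \eqref{eq:first} against the triangle measure. Using $\eps\bK\le C$ and $\eps\bK^{(2)}\le C$, we find for each $x$
\[
\eps^2\int\bK\,\bK^{(2)}\bigl(\bK^{(2)}+\bK^{(3)}\bigr)(x,x')\,dx'\le C\eps\int\bigl[(\bK^{(2)})^2+\bK\,\bK^{(3)}\bigr](x,x')\,dx'=2C\eps\bK^{(4)}(x,x),
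\]
where products of kernels are pointwise. This is $O(\eps)$. The same two integrals show that the error in \eqref{eq:second}, integrated against $\bK(x_1,x_2)\,dx_2$, is $O(\eps)$. The term $D$ in \eqref{eq:second} produces $\T_N(V,u,u)$ or $\T_N(V,V,u)$, so (ii) follows from (i).

By (ii), $\ip V{Ku}\simeq\ip V{KV}$. Also $\ip VT=\T_K(V,u,u)$, and $\log(V/\zeta)=-Ku-T/2$. Therefore
\[
\int V\Bigl(1-\log\frac V\zeta\Bigr)\simeq\int u+\ip V{KV}+\tfrac12\T_K(V,V,V).
\]
Combining this with (ii) gives (iii).
\end{proof}

Triangles enter (iii) only through the difference $N-K$. This cancellation is due to the sibling term in the definition of $V$.

\section{Proof of the pressure results}

Fix $z$ and $\nu_0$, let $|\nu|\le\nu_0$, and put $Z=ze^{\nu_0}$ and $\Gamma=\Gamma_z(\nu)$. Since $0\le p_\eps(z')\le z'$ for every $z'$, it suffices to prove Theorem \ref{th:main} for small $\eps$.

\subsection{Lower bound}

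Jensen's inequality for insertion probabilities was used in a similar way in \cite{DJPR,JJP}. Here we also need its variance term.

Take $s=\eps$ and $K=K_0$ in Section \ref{ss:onegen}. Put $z'=ze^{\nu\delta}$ and fix $\sigma\in\M$. Let $0<\zeta\le z'$ be any fugacity profile, and write $\bar u=\E u$. We claim that
\begin{equation}\label{eq:chem}
\int\sigma\log\frac\zeta{\bar u}\le\ip\sigma{K\bar u}+\tfrac12\T_K(\sigma,\bar u,\bar u)+C\eps|\Lambda| .
\end{equation}

The function $F=Ku+T/2$ takes values in $[0,C]$, so $\E e^{-F}\ge e^{-\E F}(1+c\Var F)$. By \eqref{eq:first}, $\bar u/\zeta=\E e^{-F}+O(\eps)$. Hence, pointwise,
\[
\log(\zeta/\bar u)\le K\bar u+\tfrac12\E T-c\Var F+C\eps .
\]
By Corollary \ref{cor:int}(i), $\ip\sigma T=\T_K(\sigma,u,u)\simeq\T_K(\sigma,V,V)$. Moreover $\E V=\bar u+O(\eps)$ and $\Var V\le Z^2\Var F$. We bound covariances by variances and use the bound on the marginals of the triangle measure. This gives
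\[
\E\ip\sigma T\le\T_K(\sigma,\bar u,\bar u)+C\delta\int\Var F+C\eps|\Lambda| .
\]
As $\sigma$ is bounded below, the term $C\delta\int\Var F$ is absorbed by $c\int\sigma\Var F$ when $\eps$ is small. This proves \eqref{eq:chem}.

Now let $G(\zeta)=\eps\log\Xi_\Lambda(h_{1,\eps},\zeta/\eps)$ and, for $0<t\le1$,
\[
g(t)=\min_{0\le\zeta\le z'}\Bigl[G(\zeta)-t\int\sigma\log\zeta\Bigr].
\]
The admissible set is weakly compact in $L^2(X)$. On it $G$ is weakly continuous, term by term in \eqref{eq:Xi}. The second term is convex and lower semicontinuous. So a minimizer $\zeta_t$ exists, and it is positive almost everywhere. The variations $\zeta_te^{-\tau f}$, with $\tau\ge0$ and bounded $f\ge0$, are admissible, and they show that the corresponding $\bar u$ satisfies $\bar u\le t\sigma$. By \eqref{eq:chem},
\[
\int\sigma\log\zeta_t\le\int\sigma\log(t\sigma)+t\ip\sigma{K\sigma}+\tfrac12t^2\,\T_K(\sigma,\sigma,\sigma)+C\eps|\Lambda| .
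\]
The function $g$ is concave, with supergradient $-\int\sigma\log\zeta_t$ at $t$. Also $g(t)\ge-t\log z'\int\sigma$, which tends to $0$ with $t$. Integrating over $t$ and using $G(z')\ge g(1)+\log z'\int\sigma$, we get
\[
G(z')\ge\int\sigma\Bigl(1-\log\frac\sigma{z'}\Bigr)-\tfrac12\ip\sigma{K\sigma}-\tfrac16\T_K(\sigma,\sigma,\sigma)-C\eps|\Lambda| .
\]
By Lemma \ref{lem:cycles}(i) and (iii), the right side equals $|\Lambda|\,[P+\delta(\nu\rho(\sigma)-a(\sigma))+O(\eps)]$. Maximizing over $\sigma\in\M$ gives the lower bound in \eqref{eq:main}.

\subsection{Upper bound: the renormalization step}

Differentiating with respect to the number of particles per unit volume is in the spirit of the cavity method \cite{ASS}. We change the length of the rods at the same time.

Let $\ell$ be fixed as described below. For $\eps\le s\le2\eps$ put
\[
\theta=2-\frac{2\eps}s,\qquad K=(1-\theta)K_0+\theta K_1,\qquad H=sK,\qquad\zeta=ze^{b},\quad b=\nu\,s\,q(\theta)\log\frac1\eps .
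\]
Then $H=(2\eps-s)K_0+2(s-\eps)K_1$ interpolates linearly between the two hard cores in \eqref{eq:K01}, so $0\le H\le1$. Also $|b|\le\nu_0$. The field $V$ of \eqref{eq:fields} therefore takes values in an interval $[m,Z]$, where $0<m<Z$ does not depend on $\eps$, $s$ or $\ell$. We take the $\ell$ that Lemma \ref{lem:stab} provides for this interval.

With a dot denoting $d/ds$, we have $s^2\dot\theta=2\eps$ and
\begin{equation}\label{eq:dots}
\begin{gathered}
\dot H-K=s\dot\theta\,(K_1-K_0),\qquad b-s\dot b=-2\eps\,\nu\,q'(\theta)\log(1/\eps),\\
2K-\dot H=(1-\lambda)K_0+\lambda K_1,\qquad\lambda=2\theta-2\in[-2,0].
\end{gathered}
\end{equation}
Let $L(s)=|\Lambda|^{-1}\log\Xi_\Lambda(H,\zeta/s)$. Differentiating \eqref{eq:Xi} term by term gives
\[
-s^2|\Lambda|\,\dot L=\E\Bigl[(1-s\dot b)\int u+\tfrac12\ip u{\dot Hu}\Bigr].
\]
We apply Corollary \ref{cor:int}(iii) with $N=\dot H$, and then Lemma \ref{lem:cycles}(i). We obtain
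\begin{equation}\label{eq:flow}
-s^2|\Lambda|\,\dot L=\E\bigl[S(V)-\tfrac12\ip V{N_\lambda V}+J(V)\bigr]+O(\eps|\Lambda|),
\end{equation}
where
\[
J(V)=(b-s\dot b)\int V+\tfrac12\T_{\dot H-K}(V,V,V).
\]

To estimate $J$, let $Q_r$ be the set of rods with centre in the unit cube centred at $r$. Then $J(V)=\int_\Lambda J_r(V)\,dr$, with
\[
J_r(V)=(b-s\dot b)\int_{Q_r}V+\tfrac12\T_{\dot H-K}(\mathbf 1_{Q_r}V,V,V).
\]
For $\sigma\in\M$, \eqref{eq:dots} gives $\T_{\dot H-K}(\sigma,\sigma,\sigma)=\frac23\eps\,\partial_\theta\tr(\sigma K)^3$. By Lemma \ref{lem:cycles}(iii), and since $q'\le0$,
\[
J_r(\sigma)=2\delta\,|q'(\theta)|\,[\nu\rho(\sigma)-a(\sigma)]+O(\eps)\le2\delta\,|q'(\theta)|\,\Gamma+C\eps .
\]
The quantity $J_r(V)$ involves only rods with centres within distance $4$ of $r$. The bound on the marginals of the triangle measure gives
\[
|J_r(V)-J_r(\sigma)|\le C\delta\int_{|r'-r|\le4}\|V_{r'}-\sigma\|\,dr' .
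\]
We choose the best $\sigma$ for each $r$ and apply Lemma \ref{lem:stab}. For every configuration, the bracket in \eqref{eq:flow} is then at most
\[
|\Lambda|\bigl[P+2\delta\,|q'(\theta)|\,\Gamma-c\,\df+C\delta\,\df^\gamma+C\eps\bigr].
\]
By Young's inequality, $C\delta\,\df^\gamma-c\,\df\le C\delta^{1/(1-\gamma)}\le C\eps$. Hence
\[
-\dot L\le\frac P{s^2}+\dot\theta\,|q'(\theta)|\,\Gamma\log\frac1\eps+\frac C\eps,
\]
and integration over $s$ yields
\begin{equation}\label{eq:step}
L(\eps)-\frac P\eps\le L(2\eps)-\frac P{2\eps}+(1-\ell^{-3})\,\Gamma\log\frac1\eps+C .
\end{equation}

\subsection{Conclusion of the proof of Theorem \ref{th:main}}

Let $|\Lambda|\to\infty$ in \eqref{eq:step}. Then $L(\eps)$ tends to $p_\eps(ze^{\nu\delta(\eps)})/\eps$. At $s=2\eps$ the gas consists of hard rods of length $\ell$ and diameter $2\eps/\ell^2$, with fugacity $\zeta/(2\eps)$. Contracting space by the factor $\ell$ turns it into a gas of rods of length $1$ and diameter
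\[
\eps'=2\eps/\ell^3,
\]
with fugacity $\zeta/\eps'$, in a volume $|\Lambda|/\ell^3$. So $L(2\eps)$ tends to $\ell^{-3}p_{\eps'}(\zeta)/\eps'$. Here $\log(\zeta/z)=\nu\eps'\log(1/\eps)=\nu\delta(\eps')+O(\eps)$, and $p_{\eps'}$ is Lipschitz in the logarithm of the fugacity. Define
\[
\mathcal R(\eps)=\frac{p_\eps(ze^{\nu\delta(\eps)})-P}{\eps}-\Gamma\log\frac1\eps .
\]
Since $\log(1/\eps')=\log(1/\eps)+O(1)$, inequality \eqref{eq:step} becomes
\[
\mathcal R(\eps)\le\ell^{-3}\,\mathcal R(2\eps/\ell^3)+C\qquad(0<\eps\le1/4).
\]
We have $1<\ell^3<2$. After finitely many iterations the argument therefore reaches $(1/4,1/2]$, where $\mathcal R$ is bounded. The constants add up to at most $C/(1-\ell^{-3})$. So $\mathcal R$ is bounded above, uniformly in $|\nu|\le\nu_0$. This is the upper bound in \eqref{eq:main}. \qed

\section{Proof of the virial coefficient results}

We work in $\mathbb R^3$ with $h=h_{1,\eps}$, and put $v=\int h(x,y)\,dy=2B_2$. The standard formula $B_3=\frac13h^{(3)}(x,x)$ and Lemma \ref{lem:cycles}(iii) give $B_3=\eps^3[\log(1/\eps)+O(1)]$. This is the first claim of Theorem \ref{th:virial}.

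For the second, let $Y(t)/v$ be the density at fugacity $t/v$. Penrose's identity (\cite{Pen}; see \cite[Section 5.1]{FN}) gives, for $|t|<1/e$,
\begin{equation}\label{eq:pen}
\frac{Y(t)}t=\sum_{n\ge0}\frac{(-t/v)^n}{n!}\sum_\tau\int\prod_{\{i,j\}\in\tau}h(x_i,x_j)\prod_{\{i,j\}\in E(\tau)}[1-h(x_i,x_j)]\,dx_1\cdots dx_n .
\end{equation}
Here $\tau$ runs over the $(n+1)^{n-1}$ trees on $\{0,\dots,n\}$, rooted at $0$. The set $E(\tau)$ consists of all pairs in the same generation and some non-tree pairs in consecutive generations.

A pair in $E(\tau)$ that is not a pair of siblings closes with $\tau$ a cycle of length $j\ge4$. The operator $h$ has norm at most $v$, so
\[
h^{(j)}(x,x)\le v^{j-4}h^{(4)}(x,x)\le C\eps\,v^{j-1}.
\]
Deleting the factors of all such pairs thus changes each integral in \eqref{eq:pen} by at most $Cn^2\eps v^n$. Consequently $Y(t)/t=\widehat Y(t)/t+O(\eps)$ for complex $|t|\le1/4$, where $\widehat Y$ is defined with the sibling factors only. Decomposing the trees at the root, as in \cite[Section 5.2]{FN}, gives
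\[
\widehat Y=t\,\Psi\bigl(-h(x,\cdot)\,\widehat Y/v\bigr).
\]
Put $w=h^{(3)}(x,x)/v^2=O(\delta)$. In Lemma \ref{lem:vertex} we have $\alpha=\widehat Y$, $\beta=w\widehat Y^2$ and $\bar\beta^2+\bar\gamma=O(\eps)$. Hence, for small $\eps$,
\[
\log(t/Y)=Y+\tfrac12wY^2+O(\eps).
\]
Since $Y=t+O(t^2)$ uniformly in $\eps$, the map $t\mapsto Y$ has an analytic inverse on a disc that does not depend on $\eps$. On that disc the error above is an analytic function of $Y$. The derivative of the pressure with respect to $\log t$ is the density. So, on a smaller fixed disc,
\[
1+\sum_{n\ge2}nB_n(Y/v)^{n-1}=Y\frac{d\log t}{dY}=1+Y+wY^2+O(\eps).
\]
Cauchy's estimates give $|B_n|/v^{n-1}\le C^n\eps$ for $n\ge4$. This completes the proof of Theorem \ref{th:virial}. \qed

\end{document}
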